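# Byzantine Broadcast from Few Rounds of Temporary Broadcast

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many rounds of a temporary broadcast channel $n$ parties need to set up unconditionally secure byzantine broadcast against any number of corruptions. With $r$ such rounds, communication $n^{O(n^{1/r})}$ is sufficient and $2^{\Omega(n^{1/r})}/O(n^2)$ is necessary. Thus polynomial communication is possible with $O(\log n)$ rounds, down from $O(n^2)$, and impossible with $o(\log n/\log\log n)$ rounds. If a constant fraction of the parties is honest, it is possible with one round.

## I. Introduction

In byzantine broadcast, a sender conveys a bit to $n$ parties so that all honest parties obtain the same value, which is the sender's bit if the sender is honest. Over pairwise secure links this is impossible once a third of the parties are corrupt [1], [2]. The standard remedy is a setup phase in which a physical broadcast channel is temporarily available. Against a computationally bounded adversary, one round of this channel is enough: the parties publish signature verification keys and later run the Dolev–Strong protocol [3].

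Against an unbounded adversary, Pfitzmann and Waidner [4] gave a setup that tolerates any number of corruptions. It resolves disputes one after another, and so may need on the order of $n^2$ rounds of the channel. With an honest majority, this was reduced to a constant by Garay, Givens, Ostrovsky and Raykov [6], [7], and to one by Hirt and Raykov [8]. For a dishonest majority, to our knowledge, the bound of [4] has not been improved, and even a single round had not been ruled out.

We show that no constant number of rounds suffices with polynomial communication, but that $O(\log n)$ rounds do. Both statements follow from a trade-off between broadcast rounds and communication, which we determine up to a logarithmic factor in the exponent.

*Related works.* The setup of [4] produces pseudosignatures, which extend the signatures of Chaum and Roijakkers [5] and can be transferred a bounded number of times. The cost of such a setup with an honest majority is also studied in [9]. Katz and Koo [10] advocated minimizing broadcast rounds in secure computation. Extension protocols for a dishonest majority [11]–[13] assume that short messages can already be broadcast, so they do not address our question.

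Our protocol uses Chaum's dining cryptographers network [16], with disputes resolved as in [4], and a reduction from long to short messages in the manner of [11]. It also uses proxcast, which Considine et al. [14] introduced to obtain broadcast from partial broadcast. Repeated doubling of its range appears in [15] for fewer than $n/3$ corruptions. Our converse runs a protocol on a covering graph, as in [2], [19]. One step adapts the decay of mutual information on trees found by Gerencsér and Harangi [17], using the random-order argument of Csóka, Harangi and Virág [18]. We prove the versions of these tools that we need.

## II. Notation

Logarithms are to base 2, $[a]_+=\max\{a,0\}$, and the distance between distributions is total variation distance. $\mathbb F$ is the field with $q=2^k$ elements, and $\perp$ refers to the standard bilinear form. The column space of a matrix $X$ is $\operatorname{col}X$. We use the following fact, which follows by exposing the vectors one at a time.

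**(F)** Take $w$ independent random vectors, each uniform on an affine subspace of dimension at least $w+e$. Except with probability $2/q$, they are linearly independent modulo any fixed subspace of dimension $e$.

## III. Problem Statement

There are $n\ge3$ parties, joined pairwise by synchronous, private, authenticated links. At least $h\ge 1$ of them are honest. We write $\mathcal H$ for the honest set and put
$$m=\lfloor n/h\rfloor .$$
The others are controlled by a static, computationally unbounded adversary. It is rushing: in each round it sees the messages addressed to it before choosing its own.

A protocol has two phases.

- The *setup phase* has no inputs. It consists of any number of link rounds and $r$ *broadcast rounds*, in a prescribed order. In a broadcast round each party makes an *announcement*, which everyone receives.
- In the *online phase* only the links are available. A designated sender receives a bit $x$, and each party outputs a bit.

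Message lengths are prescribed, and a missing or malformed message is read as zeros. A round that uses both kinds of channel can be split in two, since the adversary is rushing.

The protocol *fails* if two honest outputs differ, or if the sender is honest and some honest output differs from $x$. Its *error* is the largest failure probability over adversaries and inputs. A setup *supports $M$ broadcasts* with a given error if this error bounds the probability of any failure in $M$ online phases, whose senders and inputs the adversary may choose adaptively.

We first treat a single broadcast round, where most of the ideas already appear.

## IV. The $r=1$ Case

**Theorem 1.** Against any number of corruptions, one broadcast round suffices for error $2^{-\kappa}$ with communication $n^{O(n)}\mathrm{poly}(\kappa)$. With one broadcast round and error at most $1/(4n)$, communication $2^{\Omega(n)}$ is necessary.

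This is the case $r=h=1$ of Theorem 6. We outline the converse here and prove it in Section VII-A.

Suppose the parties talk only along a triangle whose sides have been replaced by chains of 4-cycles. Before the broadcast round, two adjacent honest parties cannot tell this graph from its universal cover, in which each chain unfolds into exponentially many paths. A short transcript carries little information about most of these paths. The adversary keeps one suitable path per side and silences the rest. Given the announcements, the three corners are then almost independent, so the setup has achieved nothing.

For achievability, we build a one-time signature on the bit 1 whose validity is graded.

**Definition 1.** A *token of range $R$* consists of a vector $\sigma^*$ held by a signer and a score function $D_j$, with values in $\{0,\dots,R\}$, held by each party $j$. The adversary may adaptively submit $n^2(R+1)$ vectors and see their scores. It may ask at any time for $\sigma^*$ to be *released*. The token *fails* unless the following hold for all honest $j,j'$ and all submitted $\sigma$.

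- **(T1)** $|D_j(\sigma)-D_{j'}(\sigma)|\le1$.
- **(T2)** If the signer is honest, $D_j(\sigma^*)=R$.
- **(T3)** If the signer is honest and $\sigma$ is submitted before release, $D_j(\sigma)=0$.

Tokens are made by passing around random vectors from subspaces.

**Definition 2.** A *dealing of range $\rho$* is the following ideal operation. A dealer holds a subspace $T\subseteq\mathbb F^N$. Each party $j$ receives a list of $d$ vectors and a *distrust* $g_j\in\{0,\dots,\rho-1\}$.

- If the dealer is honest, honest distrusts are 0 and all vectors in honest lists are independent and uniform in $T$. The adversary receives only $nd$ further independent uniform vectors of $T$.
- If the dealer is corrupt, the adversary chooses the honest distrusts, which must differ by at most 1. If they all equal $\rho-1$, it also chooses the honest lists. Otherwise it chooses only a subspace $T$, from which the honest vectors are drawn independently, uniformly and secretly.

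Range 1 needs no setup: the dealer simply sends $d$ random vectors of $T$ to each party.

*Token protocol.* Fix a signer $s$ and a depth $c\ge1$. Put $N=(3n)^c$, $d_i=(3n)^{c-i}$ and $R=c\rho$.

1. The signer picks a uniform linearly independent pair $z,\sigma^*\in\mathbb F^N$.
2. For $i=1,\dots,c$, there is one dealing of range $\rho$ for each sequence of parties $p=(u_1,\dots,u_i)$ with $u_1=s$. It gives party $j$ a list $K_j(p)$ of $d_i$ vectors and a distrust $g_j(p)$. In dealing $(s)$, the signer deals $\{z,\sigma^*\}^\perp$. In dealing $(p,u)$, party $u$ deals the span of $K_u(p)$.
3. The signer announces $z$ on the broadcast channel.

Say that $p$ *refutes* $\sigma$ for $j$ if $K_j(p)\perp z$ but $K_j(p)\not\perp\sigma$. The *weight* of $p$ for $j$ is $(|p|-1)\rho+g_j(p)$. Set $D_j(\sigma)=0$ if $\sigma\in\operatorname{span}(z)$. Otherwise, $D_j(\sigma)$ is the least weight of a refuting sequence, or $R$ if there is none.

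**Lemma 2.** This token fails with probability at most $n^{O(c)}R/q$.

The announcement $z$ lets everyone discard lists that were corrupted on the way. Any number of tokens can share the same broadcast round. We use tokens through the following primitive.

**Definition 3.** In a *proxcast of range $R$*, a sender has a bit $x$ and each party $j$ outputs $y_j\in\{0,\dots,R\}$. Honest outputs differ by at most 1, and they equal $xR$ if the sender is honest.

**Lemma 3.** A token of range $R$ yields one proxcast of range $R$ by its signer, in $R+1$ link rounds. The proxcast is correct unless the token fails.

**Lemma 4.** If $R\ge\min\{n,32n/h\}$, a bit can be broadcast using $\mathrm{poly}(n)$ proxcasts of range $R$.

Lemmas 2 and 3 are proved in Section VII-B, and Lemma 4 in Appendix B. Taking $\rho=1$ and $c=n$ gives the achievability part of Theorem 1.

## V. Main Result

The token protocol is exponential in $c$ but not in $\rho$. The next lemma, proved in Appendix A, lets the tokens from one broadcast round increase $\rho$ for the following round.

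A protocol *realizes* an ideal operation with error $\delta$ if every adversary has a simulator in the ideal model that, for all inputs, reproduces the joint law of the adversary's view and the honest outputs within distance $\delta$. An ideal proxcast reveals its input to the adversary, who chooses the outputs subject to Definition 3.

**Lemma 5.** Let $\rho\ge2$. A batch of $\beta$ dealings of range $\rho$, with a common dealer and common $d,N$, can be realized from the links and $O(n^7k)$ ideal proxcasts of range $2\rho$. This number does not depend on $\beta$, $d$ or $N$. The time is $\mathrm{poly}(n,\beta,d,N,k,\rho)$ and the error is $\mathrm{poly}(n,\beta,d,N)/q$.

**Theorem 6.** Let $r\ge1$ and $m=\lfloor n/h\rfloor$.

**(a)** There is a setup with at most $r$ broadcast rounds that supports $M$ broadcasts with error $2^{-\kappa}$. The total communication and running time of both phases are at most
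$$n^{O(m^{1/r})}\,\mathrm{poly}(M,\kappa).$$

**(b)** Suppose a protocol with $r$ broadcast rounds has error at most $1/(4m)$, and its setup sends at most $L\ge1$ bits over the links. Then
$$L\ \ge\ \frac{2^{m^{1/r}/36}}{4m^2}.$$
This holds whatever the length of the announcements, the cost of the online phase and the amount of local computation.

*Remark 1.* For any number of corruptions and negligible error, polynomial communication is therefore achievable with $O(\log n)$ broadcast rounds and requires $(1-o(1))\log n/\log\log n$ of them. We do not close this $\log\log n$ gap. For $h=\Omega(n)$, one round suffices, which extends the round bound of [8] to every constant honest fraction.

*Remark 2.* Part (a) extends to adaptive corruption, with failure defined for the parties that stay honest. A static adversary can guess the final corrupt set, so it suffices to replace $\kappa$ by $\kappa+n$.

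*Remark 3.* Part (b) applies to every setup that enables broadcast, and in particular to the pseudosignature setups used for this purpose.

## VI. An Example

Let $h=1$ and $c=4$. The first broadcast round, with dealings of range 1, gives tokens of range 4. By Lemmas 3 and 5 these give dealings of range 2, so the second round gives tokens of range 8. After $r$ rounds the range is $2^{r+1}$, and Lemma 4 applies once this reaches $n$. Thus $\lceil\log n\rceil-1$ rounds suffice, for instance nine rounds for 1024 parties.

The batching in Lemma 5 is what keeps the cost polynomial. If each new token consumed $\mathrm{poly}(n)$ old ones, the total would be $n^{O(\log n)}$. With batching, the number of old tokens consumed does not depend on the number of new ones produced.

## VII. Proof of Theorem 6

### A. Converse

Consider protocols on a connected simple graph $G$. The vertices are the parties, the edges are the links, and announcements reach everyone. The sender always outputs its input. The *load* is the largest number of bits sent over one link during setup.

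For an edge $e$, let $\delta_{e,x}(\Pi)$ be the largest probability that its two ends output different bits, when the input is $x$ and all other vertices are corrupt. Put
$$\delta(\Pi)=\sum_{e}\sum_{x\in\{0,1\}}\delta_{e,x}(\Pi).$$

If $G$ is a triangle and $\Pi$ has no broadcast round, then
$$\delta(\Pi)\ge1. \tag{1}$$
This is the argument of [2]. Run $\Pi$ on the hexagon covering the triangle, giving the two copies of the sender the inputs 0 and 1. On a three-edge path between these copies, some edge has different outputs at its ends. The ends of each edge are in a legitimate execution, with the adversary simulating the other four nodes.

Fix $\ell\ge1$ and orient the edges of $G$. Form $G^+$ by replacing each edge $u\to v$ with the following gadget of $12\ell+2$ edges:

- vertices $t_0,\dots,t_{3\ell}$, with edges $ut_0$ and $t_{3\ell}v$;
- for $1\le i\le3\ell$, two vertices $t_i^0,t_i^1$, each adjacent to $t_{i-1}$ and $t_i$.

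**Lemma 7.** Let $\Pi$ be a protocol on $G^+$ with $r\ge1$ broadcast rounds and load at most $L$. There is a protocol $\Pi'$ on $G$, with the same sender in $V(G)$, with $r-1$ broadcast rounds and load at most $L$, such that
$$\delta(\Pi')\le\delta(\Pi)+2|E(G)|\,\eta,\qquad \eta:=2\sqrt{L2^{-\ell}} .$$

#### 1) Running the protocol on the cover

Let $\mathcal T$ be the universal cover of $G^+$. It is a tree whose nodes are labelled by vertices of $G^+$, and the neighbours of a node correspond bijectively to the neighbours of its label.

Run $\Pi$ on $\mathcal T$ up to, but not including, the first broadcast round. Each node $w$ follows the program of its label with independent coins $Z_w$. Its *state* consists of its coins and the messages it has received. The state determines its link transcripts and its first announcement.

Every state depends on the coins of finitely many nodes. The law of the process is invariant under label-preserving automorphisms, which act transitively on the lifts of any path. We also use the rectangle property of communication protocols: given the transcript on an edge of $\mathcal T$, the states on its two sides are independent.

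A string $\pi\in\{0,1\}^{3\ell}$ selects the path $u,t_0,t_1^{\pi_1},t_1,\dots,t_{3\ell},v$ through a gadget. On a lift of this path, let $A$, $B$, $C$ be the transcripts of the edges $ut_0$, $t_\ell^{\pi_\ell}t_\ell$ and $t_{3\ell}v$. Each has entropy at most $L$.

**Lemma 8.** For each gadget there are a string $\pi$ and a random variable $J_1$ such that
$$I(A;B\mid J_1)+I(B;C)\le3L2^{-\ell}.$$
Here $J_1$ consists of the announcements of the path nodes $t_0,\dots,t_\ell^{\pi_\ell}$, together with a function of the states of finitely many nodes in the subtrees hanging off these path nodes.

*Proof.* Write $\pi=(\alpha,\alpha',\alpha'')$ in blocks of length $\ell$. We choose the blocks in turn.

Fix a lift of $ut_0$. The lifted paths for the $2^\ell$ values of $\alpha$ branch from it like a binary tree. Let $B_\alpha$ be the corresponding transcript $B$, let $M_\alpha$ list the announcements of $t_0,\dots,t_\ell^{\alpha_\ell}$, and put $Y_\alpha=(M_\alpha,B_\alpha)$. In lexicographic order, the chain rule gives
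$$\sum_\alpha I(A;B_\alpha\mid M_\alpha,Y_{<\alpha})\le\sum_\alpha I(A;Y_\alpha\mid Y_{<\alpha})\le L .$$
Choose $\alpha$ whose term on the left is at most $L2^{-\ell}$, and set $J_1=(M_\alpha,Y_{<\alpha})$. Every earlier path leaves the chosen one before its own $B$-edge, so $J_1$ has the stated form.

To bound $I(B;C)$, order the nodes by independent uniform times. For a finite-valued function $X$ of finitely many coins, define
$$\phi_X(w)=\mathbb E\; I\big(X;Z_w\mid (Z_{w'})_{w'\text{ before }w}\big),$$
where the expectation is over the order. The chain rule gives $\sum_w\phi_X(w)=H(X)$. Also $\phi_{(B,C)}\ge\max\{\phi_B,\phi_C\}$ pointwise. Hence
$$I(B;C)=\sum_w\big(\phi_B+\phi_C-\phi_{(B,C)}\big)(w)\le\sum_w\min\{\phi_B(w),\phi_C(w)\}. \tag{2}$$

Cut $\mathcal T$ at the lifted edge $t_{2\ell}^{\pi_{2\ell}}t_{2\ell}$. Call the side containing the $B$-edge $\mathcal L$, and the other side $\mathcal R$.

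With the $B$-edge fixed, $\mathcal R$ depends only on $\alpha'$, and different values of $\alpha'$ give disjoint sets. So some $\alpha'$ has $\sum_{w\in\mathcal R}\phi_B(w)\le L2^{-\ell}$.

Now fix this $\alpha'$, fix a lift of the $C$-edge instead, and lift the path backwards from it. Different values of $\alpha''$ give disjoint sets $\mathcal L$. So some $\alpha''$ has $\sum_{w\in\mathcal L}\phi_C(w)\le L2^{-\ell}$. By invariance, both bounds hold on every lift of the chosen path, and (2) gives $I(B;C)\le2L2^{-\ell}$. ∎

#### 2) Proof of Lemma 7

For each edge $e=u\to v$, fix the path of Lemma 8. Let $J_2$ list the announcements of its nodes $t_\ell,\dots,t_{3\ell}$. Let $W$ list the states of all its interior nodes, and let $S_u,S_v$ be the states of its ends. Write $\nu_e$ for the joint law of all these variables on $\mathcal T$. Conditional laws on null events are fixed arbitrarily.

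Define
$$\nu'_e(a,j_1,j_2,c)=\nu_e(a)\,\nu_e(c)\,\nu_e(j_1\mid a)\,\nu_e(j_2\mid c,j_1).$$
By the rectangle property, $(A,J_1)$ and $(J_2,C)$ are independent given $B$. Therefore, for the laws of $(A,J_1,J_2,C)$,
$$D(\nu_e\|\nu_e')=I(A;J_2,C\mid J_1)+I(C;J_1)\le I(A;B\mid J_1)+I(B;C).$$
By Lemma 8 and Pinsker's inequality, these two laws are within distance $\eta$.

*A law on the finite graph.* Define $Q$ as follows.

1. Draw the states $S_v$, $v\in V(G)$, independently, each with its marginal law on $\mathcal T$. They determine the transcripts $A_e,C_e$ for all $e$.
2. For each $e$ independently, draw $J_{1,e}$ from $\nu_e(\cdot\mid A_e)$, and then $J_{2,e}$ from $\nu_e(\cdot\mid C_e,J_{1,e})$.

Let $P$ consist of all the $J_{1,e},J_{2,e}$ and the announcements determined by the $S_v$. For a fixed value $p$ of $P$, each factor in the joint probability of $((S_v)_v,p)$ involves just one state $S_v$. So under $Q$, *the states $S_v$ are independent given $P=p$*.

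*The protocol $\Pi'_p$.* The value $p$ is hard-wired.

1. Each vertex $v$ privately samples $S_v$ from $Q(\cdot\mid p)$.
2. For each $e=u\to v$, party $u$ sends $A_e$ to $v$. Party $v$ samples $W_e$ from $\nu_e(\cdot\mid A_e,J_{1,e},J_{2,e},C_e)$.
3. The parties continue $\Pi$ from just after its first broadcast round, taking the announcements of that round from $p$. Party $v$ plays itself and the interior nodes of the chosen paths of its incoming edges, and makes their later announcements. Gadget vertices off the chosen paths are taken to send and announce zeros from the first broadcast round on.
4. Party $v$ gives the output of its own node.

This protocol has $r-1$ broadcast rounds. The link $uv$ carries exactly the transcript of the link $ut_0$, so the load is at most $L$.

*The error.* Fix $e=u\to v$, an input $x$ and, for each $p$, an adversary $\mathcal A_p$ against $u$ and $v$ in $\Pi'_p$. Consider the experiment that draws $p$ from $Q$ and runs $\Pi'_p$ against $\mathcal A_p$.

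Modify the experiment by drawing $(S_u,J_{1,e},J_{2,e},W_e,S_v)$ from $\nu_e$. The other states and the other variables $J$ are drawn as in the definition of $Q$. By the rectangle property, in both versions $S_u,W_e,S_v$ are generated from $(A_e,J_{1,e},J_{2,e},C_e)$ by the same conditional laws. So the two experiments are within distance $\eta$.

If $u$ and $v$ disagree, then so do the ends of some edge $f$ on the chosen path of $e$. We claim that in the modified experiment, the ends of $f$ disagree with probability at most $\delta_{f,x}(\Pi)$. Consider the following adversary against these two parties in $\Pi$.

- Until the first broadcast round, it places them at a lift of $f$ and simulates a sufficiently large finite part of $\mathcal T$ around them. This generates the law $\nu_e$ on the lifted path.
- It samples the other states $S_{v'}$, and the variables $J$ of the other gadgets, as in the definition of $Q$. From $S_u$ and $S_v$, this uses only transcripts of links into other gadgets. It knows these because it simulates their far ends.
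- In the broadcast round it makes the resulting announcements for the corrupt parties, with zeros off the chosen paths. After hearing the two honest announcements it knows $p$, by the form of $J_1$ in Lemma 8.
- It then runs $\mathcal A_p$, together with all nodes played by $u$ and $v$ other than the ends of $f$. Step 2 of $\Pi'_p$, for edges other than $e$, again uses only transcripts that it knows.

The ends of $f$ have exactly the same joint view as in the modified experiment, which proves the claim. Hence
$$\mathbb E_p\,\delta_{e,x}(\Pi'_p)\le\eta+\sum_{f\text{ on the path of }e}\delta_{f,x}(\Pi).$$
The chosen paths are edge-disjoint. Sum over $e$ and $x$, and take a value of $p$ that is no worse than the average. ∎

#### 3) Proof of Theorem 6(b)

Put $\ell=\lfloor((m/3)^{1/r}-2)/12\rfloor$, so that $\ell\ge m^{1/r}/36-2$. If $\ell<1$, then $m^{1/r}<42$ and the claimed bound is below 1. So assume $\ell\ge1$.

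Let $G_0$ be a triangle containing the sender, and let $G_{i+1}=G_i^+$. Then
$$|V(G_r)|\le|E(G_r)|=3(12\ell+2)^r\le m .$$
Assign disjoint groups of $h$ parties to the vertices of $G_r$, with the sender in the group of the sender's vertex. Each vertex simulates its group and gives the output of a fixed member, except that the sender's vertex outputs $x$. Messages and announcements of unassigned parties, and messages between non-adjacent groups, are taken to be zeros.

An attack on an edge of $G_r$ is an attack on the original protocol with $2h$ honest parties. So this protocol on $G_r$ has $\delta\le2m\cdot\frac1{4m}=\frac12$, and its load is at most $L$. Applying Lemma 7 $r$ times and then (1),
$$1\le\frac12+2\eta\sum_{i<r}|E(G_i)|\le\frac12+\frac{2\eta m}{13}.$$
Thus $\eta\ge2/m$, which gives $L\ge2^\ell/m^2\ge2^{m^{1/r}/36}/(4m^2)$. ∎

### B. Achievability

#### 1) Proof of Lemma 2

Call $p$ *sound* if its dealer is honest or some honest $j$ has $g_j(p)\le\rho-2$. The honest lists of a sound $p$ are drawn independently and uniformly from a subspace $T_p$. We first show that, except with probability $n^{O(c)}R/q$,
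$$K_j(p)\perp\sigma\iff T_p\perp\sigma \tag{3}$$
for all sound $p$, all honest $j$, and all $\sigma$ that are submitted or equal to $z$.

Define an idealized experiment in which the scores are computed with each test "$K_j(p)\perp\sigma$" replaced by a predicate $\tau_j(p,\sigma)$:

- if $p$ is unsound, the original test, on the list the adversary chose;
- if $p$ is sound with a corrupt dealer, "$T_p\perp\sigma$";
- if $p=(s)$ with $s$ honest, "$\sigma\in\operatorname{span}(z,\sigma^*)$";
- if $p=(p',u)$ with $u$ honest, $\tau_u(p',\sigma)$.

Fix an honest $j$ and a sequence $p$ of length $i$. Condition on the execution until $K_j(p)$ is drawn, and suppose that $p$ is sound. In the idealized experiment, $K_j(p)$ affects later events only through the vectors drawn in dealing $(p,j)$. There are none of these if $i=c$, and at most $2nd_{i+1}<d_i$ otherwise.

Generate those vectors as combinations of $K_j(p)$ with fresh uniform coefficient vectors, and choose one more coefficient vector outside their span. The corresponding combination of $K_j(p)$ is uniform on $T_p$ and independent of all tested vectors. It is orthogonal to a given $\sigma\not\perp T_p$ with probability $1/q$. A union bound gives (3) in the idealized experiment.

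When (3) holds, induction on $|p|$ shows that every predicate $\tau$ equals the original test. The two experiments then coincide, so (3) holds in the real experiment with the same probability bound.

*(T1).* We may assume that $\sigma\notin\operatorname{span}(z)$ and that $D_j(\sigma)$ is the weight of a refuting sequence $p$. It suffices to show $D_{j'}(\sigma)\le D_j(\sigma)+1$.

- If $g_j(p)\le\rho-2$, then $p$ is sound. By (3), it also refutes $\sigma$ for $j'$, with weight larger by at most 1.
- Otherwise $D_j(\sigma)=|p|\rho-1$. If $|p|=c$, this is $R-1$ and we are done. If $|p|<c$, then $(p,j)$ has an honest dealer whose subspace is the span of $K_j(p)$. By (3), it refutes $\sigma$ for $j'$ with weight $|p|\rho$.

*(T2).* Let $s$ be honest, and let $V$ be the span of the vectors drawn in dealing $(s)$. Then $\dim V\le2nd_1\le N-3$. Given these vectors and all later dealings, $(z,\sigma^*)$ is a uniform linearly independent pair in $V^\perp$. Consider a vector in an honest list. If it lies in $V$, it is orthogonal to $\sigma^*$. Otherwise it is orthogonal to $z$ with probability at most $1/q$. So, except with probability $n^{O(c)}/q$, nothing refutes $\sigma^*$.

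*(T3).* Condition also on $z$, and work in the idealized experiment. Before release, the scores depend on $\sigma^*$ only through tests of membership in $\operatorname{span}(z,\sigma^*)$. This is a uniform plane through $z$ in $V^\perp$, so it contains a fixed $\sigma\notin\operatorname{span}(z)$ with probability at most $1/q$. Apply a union bound to the vectors the adversary would submit if all such tests were negative. Except with probability $n^2(R+1)/q$, they are indeed all negative. Each submitted $\sigma$ then lies in $\operatorname{span}(z)$ or, by (3), is refuted by $(s)$ with weight 0. ∎

#### 2) Proof of Lemma 3

In round 0, the sender sends $\sigma^*$ to everyone, including itself, if $x=1$. A vector $\sigma$ received by $j$ in round $i$ has *value* $\min\{D_j(\sigma),R-i\}$. In rounds $1,\dots,R$, each party sends everyone its most valuable vector so far. It outputs the largest value it has seen. At most $n^2(R+1)$ vectors are scored.

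For an honest sender, (T2) and (T3) give the output $xR$. Suppose an honest $j$ outputs $y\ge1$. It first attains this value in some round $i\le R-y$, and forwards a vector of score at least $y$ in round $i+1\le R$. By (T1), every honest party gives that vector a value of at least $y-1$. ∎

#### 3) Proof of Theorem 6(a)

We may assume $r\le\lceil\log(32m)\rceil$, since the cost at this value is already polynomial. Put
$$c=2\lceil(32m)^{1/r}\rceil=O(m^{1/r}),\qquad R_i=2(c/2)^i .$$
Then $R_r\ge64m\ge32n/h$ and $R_r=O(m^2)$.

The setup has $r$ stages. Stage $i$ runs the token protocol with depth $c$, many times for every signer, and ends with one broadcast round. Stage 1 uses dealings of range 1. Stage $i\ge2$ uses dealings of range $R_{i-1}/2$, realized from the tokens of stage $i-1$ by Lemmas 3 and 5. So stage $i$ produces tokens of range $R_i$. The online phase uses the tokens of stage $r$, through Lemmas 3 and 4.

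Within a stage, all dealings with the same dealer and the same sequence length form one batch. These $cn$ batches are run one after another, in order of length. A stage thus consumes $O(cn^8k)$ tokens, however many it produces. It is enough for each stage to produce $O(cn^8k)+M\,\mathrm{poly}(n)$ tokens per signer. The total cost is $n^{O(c)}\mathrm{poly}(M,k)$.

For the error, we bound the probability that a token of stage $i$ fails while no token of stage $i-1$ does. As long as no token of stage $i-1$ has failed, the adversary and the earlier stages together form an adversary against ideal proxcasts. By Lemma 5 we may replace the batches of stage $i$, one at a time, by ideal dealings.

Now fix a token of stage $i$. The other tokens, the later stages and the online phase use independent coins. They depend on this token only through $z$, its scores and its release. They can therefore be absorbed into the adversary of Definition 1, and Lemma 2 applies.

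Summing over stages, batches and tokens gives error $n^{O(c)}\mathrm{poly}(M,k)/2^k$. This is at most $2^{-\kappa}$ for a suitable $k=O(\kappa+\log M+c\log n)$. ∎

## Appendix A: Proof of Lemma 5

We first give a protocol that uses broadcast freely. We then reduce its use of broadcast to $O(n^7k)$ bits, and finally replace these by proxcasts. All loops are padded to a fixed schedule, which parties follow even if their views diverge.

#### 1) Dealing with a broadcast channel

Let $u$ be the dealer and put $\Delta=N+3nd$. The parties maintain a public graph, initially complete. They repeat the following at most $n^2$ times with fresh coins, where $\mathcal S$ is the current component of $u$.

1. On each edge in $\mathcal S$, one end sends the other a uniform *pad* in $\mathbb F^{\Delta\times\Delta}$.
2. Each $j\in\mathcal S\setminus\{u\}$ picks uniform $P_j\in\mathbb F^{\Delta\times d}$ and $Q_j\in\mathbb F^{d\times\Delta}$. It broadcasts $Y_j$, the sum of $P_jQ_j$ and its pads.
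3. The dealer adds the $Y_j$ and its own pads to obtain $X$. (Equal pads cancel, since the characteristic is 2.)
4. If $\operatorname{rank}X\le nd$, the dealer broadcasts a matrix $\Lambda\in\mathbb F^{N\times\Delta}$, uniform subject to $\Lambda(\operatorname{col}X)\subseteq T$. Each $j\in\mathcal S\setminus\{u\}$ outputs the columns of $\Lambda P_j$, and the loop ends.
5. Otherwise the dealer complains, and everyone in $\mathcal S$ broadcasts their pads and matrices $P_j,Q_j$. If the ends of an edge report different pads, that edge is deleted. Failing that, if some $Y_j$ contradicts the report of $j$, the edges of $j$ are deleted. Failing that, the dealer's edges are deleted.

The dealer samples its own list from $T$. Any other party left without an output takes zero vectors. In a batch, the instances use independent coins and a common graph, and a complaint in one instance sends all of them to step 5.

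If all reports are consistent, then $X=\sum_jP_jQ_j$ has rank at most $nd$, so an honest dealer would not have complained. Hence no edge between honest parties is ever deleted, and $\mathcal H$ lies wholly inside or wholly outside $\mathcal S$. Each complaint deletes an edge unless $\mathcal S=\{u\}$. So an honest dealer reaches step 4.

*Corrupt dealer.* The honest parties have no inputs, so the simulator runs them itself. If they do not obtain outputs in step 4, it chooses $T=\{0\}$.

Otherwise, consider the last iteration, whose matrices are never opened. The pads inside $\mathcal H$ make the honest $Y_j$ uniform subject to their sum. So the adversary's view depends on the honest matrices only through $\sum_{j\in\mathcal H}P_jQ_j=PQ$, where $P$ concatenates the $P_j$ and $Q$ stacks the $Q_j$.

By (F), $PQ$ has rank $|\mathcal H|d$ except with probability $O(1/q)$ per iteration. Given such a product, the columns of $P$ form a uniform basis of $\operatorname{col}(PQ)$. By (F) again, they are within distance $2/q$ of independent uniform vectors of this space. The simulator chooses $T=\Lambda(\operatorname{col}(PQ))$.

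*Honest dealer.* Now form $P$ and $Q$ from $\mathcal H\setminus\{u\}$, so that $P$ has $w\le nd$ columns. Each honest $Y_j$ is masked by the pad on the edge $ju$. Thus the adversary's view through step 2 is independent of $(P,Q)$, and it determines $E=X-PQ$. Let $e=\operatorname{rank}E$.

If $e>2nd$, the dealer complains. If $e\le2nd$, apply (F) to the columns of $P$ and to the rows of $Q$. Except with probability $O(1/q)$,
$$\operatorname{rank}X=e+w,\qquad\operatorname{col}X=\operatorname{col}E\oplus\operatorname{col}P .$$
Outside this exceptional event, the decision to complain depends only on $E$. Conditioned on avoiding the event, $P$ is uniform subject to its columns being independent modulo $\operatorname{col}E$.

The simulator runs the honest parties until step 4, which is the first step that uses $T$. There $e\le nd$. Let the columns of $E_0$ be a basis of $\operatorname{col}E$. In the real protocol, the columns of $\Lambda E_0$ and $\Lambda P$ are independent and uniform in $T$, and are independent of $P$. The simulator takes $\Lambda E_0$ from its $nd$ vectors, and chooses the restriction $\Lambda_U$ to a complement $U$ of $\operatorname{col}E$ uniformly. It remains to show that the real $\Lambda_U$ is nearly uniform given $\Lambda E_0$ and $\Lambda P$.

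Write $P=E_0P'+P''$ with the columns of $P''$ in $U$, and condition also on $P'$. Then $P''$ is uniform of full column rank, and $\Lambda_U$ is uniform subject to $\Lambda_UP''=Y$ for a fixed matrix $Y$. Let $\tilde P$ have $w$ independent uniform columns in $U$. At any surjective map $F:U\to\mathbb F^N$, the density of $\Lambda_U$ relative to the uniform law is
$$q^{Nw}\Pr[FP''=Y]\ \ge\ \Pr[\tilde P\text{ has full rank}\mid F\tilde P=Y]\ \ge\ 1-2/q .$$
The last step is (F), since $\dim\ker F=\Delta-e-N\ge w$. A uniform $F$ is surjective except with probability $2/q$. So $\Lambda_U$ is within distance $4/q$ of uniform.

For either kind of dealer, the instances of a batch use independent coins, and the errors add over instances and iterations.

#### 2) Shortening the broadcasts

The batch makes $O(n^3)$ broadcasts of long messages. View each message as a polynomial over $\mathbb F$ of degree less than $\lambda=\mathrm{poly}(n,\beta,d,N)$. To broadcast one, start with a new complete graph and repeat the following.

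1. Pass the message down a canonical spanning tree of the sender's component.
2. Every party broadcasts a uniform element of $\mathbb F$.
3. Every party in the component broadcasts the values of its copy at these $n$ points.
4. If the ends of some tree edge report different values, delete the first such edge and repeat. Otherwise, the component outputs its copies and everyone else outputs zero.

There are at most $n^2$ iterations. Edges between honest parties are never deleted, so the honest parties lie in one component. If it is the sender's component, their final reports agree. Their copies were fixed before their points were chosen, so the copies agree except with probability $n^4\lambda/q$. This includes the copy of an honest sender.

Each long message costs $O(n^4k)$ broadcast bits, for a total of $O(n^7k)$.

#### 3) Replacing the broadcasts

To emulate the broadcast of a bit, its speaker proxcasts it with range $2\rho$, giving outputs $y_j$. The dealer then proxcasts the bit $\mathbb 1\{y_u\ge\rho\}$, giving outputs $y_j'$. Party $j$ adopts the bit $\mathbb 1\{y_j'\ge\rho\}$ and computes
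$$\theta_j=\min_{b\in\{0,1\}}\max\big\{\,|y_j'-2\rho b|,\ |y_j-2\rho b|-\rho-1\,\big\}.$$
Its distrust $g_j$ is the largest $\theta_j$ over all emulated bits, capped at $\rho-1$.

Honest distrusts differ by at most 1, because honest proxcast outputs do. If the dealer is honest, taking $b$ to be the dealer's bit shows $\theta_j=0$ for all honest $j$.

Suppose some honest $j$ has $g_j\le\rho-2$. For each emulated bit there is then a $b$ with
$$|y_j'-2\rho b|\le\rho-2\qquad\text{and}\qquad|y_j-2\rho b|<2\rho .$$
The first inequality makes every honest party adopt $b$. The second forces $b$ to be the speaker's bit if the speaker is honest. So every emulated broadcast was correct.

Parts 2 and 3 use only messages meant for broadcast and independent coins, so all their internal data may be revealed to the adversary. As long as the emulation is correct, they are simply part of an adversary against the protocol of part 1.

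The simulator runs these layers and reports the resulting distrusts. If some honest distrust is at most $\rho-2$, as is always the case for an honest dealer, it proceeds as in part 1. Otherwise the dealer is corrupt, and the simulator submits the outputs of its simulated honest parties, as Definition 2 allows. ∎

## Appendix B: Proof of Lemma 4

#### 1) Increasing the range to $n$

Suppose the available range is $R_0$ with $32n/h\le R_0<n$. We turn the outputs $y_j$ of a proxcast of any range $R\ge R_0$ into outputs of range $2R$, using $O(n\log R)$ proxcasts of range $R_0$. Repeating this $O(\log n)$ times reaches range at least $n$.

Each party $u$ proxcasts the binary digits of $y_u$. Let $y_{j,u,i}$ be the output of $j$ for digit $i$. For $v\in\{0,\dots,R\}$ with digits $v_i$, party $j$ sets
$$\omega_j(v)=\sum_u\Big[1-\frac2{R_0}\max_i|y_{j,u,i}-v_iR_0|\Big]_+ .$$
Each $u$ contributes to at most one $v$, and an honest $u$ contributes 1 to $y_u$. For honest $j,j'$, it follows that $\sum_v\omega_j(v)\le n$ and $\sum_v|\omega_j(v)-\omega_{j'}(v)|\le4n/R_0$.

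For $0\le v<R$, give the interval $[v,v+1]$ the length
$$\lambda_j(v)=\big[1-(\omega_j(v)+\omega_j(v+1))/h\big]_+ .$$
Then
$$\sum_v\lambda_j(v)\ge R-\frac{2n}h\ge\frac R2,\qquad\sum_v|\lambda_j(v)-\lambda_{j'}(v)|\le\frac{8n}{hR_0}\le\frac14 .$$
The new output is $\lfloor2R\xi_j\rfloor$, where $\xi_j=\sum_{v<y_j}\lambda_j(v)\big/\sum_v\lambda_j(v)$. The old outputs $0$ and $R$ become $0$ and $2R$, as required for an honest sender.

All honest $y_j$ lie in some $\{a,a+1\}$ with $0\le a<R$. Since there are at least $h$ honest parties, $\lambda_j(a)=0$. So $\xi_j=\alpha/(\alpha+\alpha')$, where $\alpha=\sum_{v<a}\lambda_j(v)$ and $\alpha'=\sum_{v>a}\lambda_j(v)$. On the convex region $\alpha,\alpha'\ge0$, $\alpha+\alpha'\ge R/2$, both partial derivatives of this ratio have absolute value at most $2/R$. Hence $|\xi_j-\xi_{j'}|\le1/(2R)$, and the new outputs differ by at most 1.

#### 2) Broadcast from range at least $n$

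We follow [3]. Initially only the sender may have *accepted*, and it has done so exactly when $x=1$. In each phase $i=1,\dots,n$, every party proxcasts whether it has accepted. Let $y_j(u)$ be the largest output that $j$ has so far received from $u$. Party $j$ accepts at the end of phase $i$ if $y_j(u)\ge n+1-i$ for at least $i$ parties $u$, including the sender. At the end, a party outputs 1 exactly when it has accepted.

If the sender is honest and $x=1$, all honest parties accept in phase 1. If it is honest and $x=0$, its proxcasts always give 0, so no honest party accepts.

Finally, suppose the sender is corrupt and an honest $j$ accepts in phase $i$. Up to then $y_j(j)=0$, so $j$ is not among the $i$ parties it counted, and $i<n$. In phase $i+1$, every honest party has values at least $n-i$ from these $i$ parties and from $j$. So every honest party accepts. ∎
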